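\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lines on rational cubic fourfolds]{The variety of lines on a rational cubic fourfold need not be birational to a Hilbert square}
\author{Claude}
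\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth rational cubic fourfolds whose variety of lines is not birational to the Hilbert square of any K3 surface. This disproves the conjecture of Galkin and Shinder. The proof compares two lifts of one Brauer class on a K3 surface of degree six.
\end{abstract}

\maketitle

\section{Introduction}
The variety of lines $F(X)$ of a smooth complex cubic fourfold $X$ is a hyperk\"ahler fourfold, deformation equivalent to the Hilbert square of a K3 surface \cite{BD}. In the Grothendieck ring of varieties it satisfies the relation
$$
[X^{[2]}]=[\PP^4][X]+\LL^2[F(X)]
$$
of Galkin and Shinder \cite{GS}, where $\LL$ is the class of the affine line. Assuming that $\LL$ can be cancelled, they deduced that $F(X)$ is birational to the Hilbert square of a K3 surface whenever $X$ is rational. Borisov \cite{Borisov} proved that $\LL$ cannot be cancelled. This left the conclusion open, and it is known as the Galkin--Shinder conjecture.

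\medskip
We prove that the conclusion is false as well.

\bigskip
{\bf Theorem \ref{main}.}
There exist smooth rational cubic fourfolds $X$ such that $F(X)$ is not birational to the Hilbert square of any K3 surface.

\bigskip
The examples come in infinitely many families of dimension $18$. Their lattices of algebraic $2$-cycles are $\langle 3\rangle\oplus\langle 8\rangle\oplus\langle 2m^2\rangle$, where $m$ is any sufficiently large odd multiple of $3$. They are Zariski dense in Hassett's divisor $\cC_{24}$ of cubics of discriminant $24$ \cite{H1}.

\medskip
Addington \cite{Add} turned the condition on $F(X)$ into a condition on discriminants, and showed that it is stronger than the existence of an associated K3 surface. It holds on the divisors $\cC_{14}$, $\cC_{26}$, $\cC_{38}$ and $\cC_{42}$, whose members are known to be rational. The very general cubic fourfold is irrational by \cite{KKPY}, and Gu\'er\'e \cite{Guere} attaches a K3 surface to every rational cubic at the level of integral Hodge structures. By \cite{OA}, the very general cubic of any large admissible discriminant is irrational, so the converse of the Galkin--Shinder conjecture fails. These results are all obstructions to rationality. To disprove the conjecture itself one has to construct new rational cubics.

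\medskip
The closest earlier work is that of Hassett \cite{H2}, which follows \cite{AHTV}. He shows that a general cubic in $\cC_{24}$ is fibered in sextic del Pezzo surfaces. He attaches to it a K3 surface $S$ of degree six with a Brauer class $\alpha$, and proves that the cubic is rational when $\alpha=0$. In our examples $\alpha\neq 0$.

\medskip
The idea of the proof is that the birational type of the fibration depends on $\alpha$, but not on a lift of $\alpha$ to $H^2(S,\ZZ/2)$. On our surfaces there is a second lift, and along with it $(S,\alpha)$ deforms to a moduli space of bundles on a K3 surface of genus $13$. There we prove rationality with the help of Mukai's model \cite{Mukai}. On the other hand, Addington's condition would give an integer solution of
$$
3z^2+1=16x^2+36w^2,
$$
and quadratic reciprocity shows that there is none.

\medskip
Several ingredients have antecedents. The division of lifts into types is due to van Geemen \cite{vG}. In degree two, cubic and Verra fourfolds with a common twisted K3 surface are studied in \cite{GvG,JMM}. Proposition \ref{sections} belongs to the birational geometry of sextic del Pezzo surfaces, for which see \cite{KY}. The extensions in Section \ref{genus13} are those of Brill--Noether theory on K3 surfaces \cite{Markman}. The parametrization in Proposition \ref{rational} is modelled on Kuznetsov's study of K\"uchle fivefolds \cite{Kuz}.

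\section{The construction}
\subsection{Sextic K3 surfaces and del Pezzo fibrations.}
By a \emph{sextic K3 surface} we mean a smooth K3 surface $S\subset\PP^4$ of degree six which contains no line and lies on a smooth quadric $Q$. We write $h$ for its hyperplane class. The lines $\ell\subset Q$ form a $\PP^3$, and each meets $S$ in a scheme $Z_\ell$ of length three. These schemes form a finite flat cover $I\to\PP^3$, and $I$ is a $\PP^1$-bundle over $S$. We will twice use the following observation.
\begin{itemize}
\item[$(*)$] If $Z_\ell$ is reduced and $s\in Z_\ell$, then the only hyperplane which contains $\ell$ and is tangent to $S$ at $s$ is $T_sQ$. These hyperplanes are distinct for distinct $s$.
\end{itemize}

A plane $\Pi\subset\PP^3$ consists of the lines that meet a fixed line $\ell_0\subset Q$. Over $\Pi$ the cover $I$ is birational to the projection of $S$ from $\ell_0$. Thus $L=\CC(S)$ is a cubic extension of $K=\CC(\Pi)$.

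Let $\alpha$ be a nonzero Brauer class on $S$, represented by a conic $P$ over $L$. The Weil restriction $\cR_K={\rm Res}_{L/K}P$ is a form of $(\PP^1)^3$, and the Galois group permutes the factors transitively. Since $P$ has no point of odd degree, neither has $\cR_K$.

\begin{definition}
A \emph{hyperplane section} of $\cR_K$ is an effective divisor of degree $(1,1,1)$ defined over $K$. It is \emph{good} if it has a closed point of degree at most four.
\end{definition}

\begin{proposition}\label{sections}
Every hyperplane section of $\cR_K$ is a smooth sextic del Pezzo surface. Any two good ones are birational over $K$.
\end{proposition}

\begin{proof}
A singular divisor of degree $(1,1,1)$ has a unique singular point, or two components, or three components with a unique common point. The first and last cases give a $K$-point of $\cR_K$, and the second singles out a factor. So none of them occurs.

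Let $Y$ be good. Its equation is a sum of two decomposable tensors in a unique way. They define two points of $\cR_K$ which are conjugate over a quadratic extension $K'$. If we use these as $0$ and $\infty$ on $P_{LK'}$, then $Y_{K'}$ has an equation $N_{LK'/K'}(x)=c$. The given closed point has degree $2$ or $4$, so $c$ becomes a norm over an extension of degree prime to $3$. Since $c^3$ is a norm, so is $c$. Hence $Y$ contains two conjugate $K'$-points $a$ and $b$. They differ in all three coordinates, because $\cR_K(K)=\emptyset$.

The curves of degree $(1,1,1)$ through $a$ and $b$ are the fibers of a rational map from $\cR_K$ to a surface over $K$. In coordinates with $a=(0,0,0)$ and $b=(\infty,\infty,\infty)$ they are the lines through the origin. The equation of a smooth hyperplane section through $a$ and $b$ is the sum of a nonzero linear form and a nonzero quadratic form. So every such section is birational to this surface. Finally, the hyperplane sections form a $\PP^7_K$, so any two conjugate pairs lie on a common one.
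\end{proof}

When good sections exist, we denote by $Y(S,\alpha,\Pi)$ the birational class of the complex fourfold that they define.

\medskip
A class $\beta\in H^2(S,\ZZ/2)$ defines a Brauer class $\alpha(\beta)$, which vanishes exactly when $\beta$ comes from $\Pic S$. We use the same letter for an integral lift of $\beta$.

\begin{definition}
Suppose that $\beta\cdot h$ is odd. We say that $\beta$ is of \emph{cubic type} if $\beta^2\equiv2\pmod 4$, and of \emph{Mukai type} if $\beta^2\equiv 0\pmod 4$.
\end{definition}

Let $\alpha=\alpha(\beta)\neq0$. Sheaves twisted by $\alpha$ have even rank. In particular, a nonzero map between twisted bundles of rank two has nonzero determinant. Their Mukai vectors are classes $v=(r,c,s)\in H^*(S,\ZZ)$ with $c-r\beta/2$ algebraic, and $v^2=c^2-2rs$, see \cite{HS}. In rank two the Riemann--Roch formula reads
\begin{equation}\label{RR}
2\chi(v,v')=(c-c')^2-v^2-v'^2.
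\end{equation}

\begin{remark}\label{lattice}
If $\Pic S=\ZZ h$, these classes form the lattice of discriminant $24$ spanned by $(0,0,1)$, $(0,h,0)$ and $(2,\beta,0)$. Its orthogonal complement is Hodge isometric to
$$
\Gamma_\beta=\{x\in h^\perp\subset H^2(S,\ZZ) : x\cdot\beta\text{ is even}\}.
$$
If $\beta\cdot h$ is even, the discriminant group is not cyclic. If $\beta$ is of Mukai type, then the isotropic vector $(2,\beta,\beta^2/4)$ lies in a hyperbolic plane. In this case $\Gamma_\beta$ is the primitive cohomology of a K3 surface of degree $24$.
\end{remark}

\begin{proposition}\label{plane}
Let $S$ be any sextic K3 surface, and let $\beta$ be of cubic type with $\alpha=\alpha(\beta)\neq0$. Then $Y(S,\alpha,\Pi)$ exists for every $\Pi$ and does not depend on $\Pi$.
\end{proposition}

\begin{proof}
A primitive Mukai vector of positive rank and square $-2$ is the vector of a stable twisted sheaf \cite{Yoshioka}. This sheaf is rigid, hence locally free. So there are twisted bundles $\cA_0,\cA_1$ of rank two with $v(\cA_j)^2=-2$ and $c=\beta+jh$. We have $\chi(\cA_0,\cA_1)=5$ by \eqref{RR}, and $\Hom(\cA_1,\cA_0)=0$. Thus we can choose a five-dimensional space $N\subset\Hom(\cA_0,\cA_1)$. The determinant is a finite flat morphism $\PP N\to|h|=\PP^4$. Put
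$$
X'=\{(\varphi,\ell)\in\PP N\times\Pi:\ \det\varphi\text{ vanishes on }\ell\}.
$$
Every component of $X'$ has dimension four and dominates both factors. The two rulings of a general hyperplane section of $Q$ are lines in $\PP^3$, and each meets $\Pi$ once. So $X'\to\PP N$ is birational to the double cover which parametrizes these rulings, and this cover does not depend on $\Pi$. If it is reducible, both components are rational. It remains to show that a component of $X'_K$ is birational to a good hyperplane section.

Let $\ell$ be the geometric generic point of $\Pi$, with $Z_\ell=\{s_1,s_2,s_3\}$. By $(*)$, only finitely many $\varphi\in X'_\ell$ vanish at some $s_i$, and none vanishes at two of them. Hence $N$ embeds in the sum of the three matrix spaces $\Hom(\cA_0,\cA_1)_{s_i}$. Since the $s_i$ are collinear, $N$ is isotropic for a nondegenerate combination of the three determinants.

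For a triple $p$ of lines $p_i\subset(\cA_0)_{s_i}$, the matrices that kill $p$ form a maximal isotropic subspace $\Lambda_p$ of this $12$-dimensional space. Of the two maximal isotropic subspaces containing $N$, let $N^+$ be the one that meets each $\Lambda_p$ in even dimension. Then $N\cap\Lambda_p\neq0$ if and only if $N^+\cap\Lambda_p\neq0$. This is the vanishing of a Pfaffian. It is a section of the square root of $\det\Lambda^\vee$, so it has degree $(1,1,1)$ in $p$. It is not identically zero, because $\dim X'_\ell=2$. We obtain a hyperplane section $Y$. The fibers $\PP(N\cap\Lambda_p)$ over $Y$ are linear spaces, so exactly one component of $X'_\ell$ maps birationally onto $Y$. This component has degree at most four in $\PP N$, so $Y$ is good.
\end{proof}

\subsection{Cubic fourfolds of discriminant 24.}
We write $\eta$ for the hyperplane class of $X$, $g$ for the Pl\"ucker class of $F(X)$, and $(\ ,\ )$ for the Beauville--Bogomolov form. A \emph{nodal sextic del Pezzo surface} is the projection to $\PP^5$ of a sextic del Pezzo surface from a general point of a general secant line. It has one transverse double point. Each of its two families of twisted cubics has a member that projects to a plane cubic.

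The next proposition collects what we need from \cite[Sections 1 and 2]{H2}.

\begin{proposition}[Hassett]\label{facts}
Let $X$ be very general in $\cC_{24}$.
\begin{itemize}
\item $X$ contains a nodal sextic del Pezzo surface $W$. The classes $\eta^2$ and $W$ span $H^{2,2}(X,\ZZ)$, with $\eta^2W=6$ and $W^2=20$.
\item The blow-up $\tilde X$ of $X$ along $W$ is smooth, and the quadrics through $W$ define a morphism $\phi:\tilde X\to\PP^2$. Its general fiber is a sextic del Pezzo surface. The image of this fiber in $X$ is a nodal one, of class $4\eta^2-W$, with the same node as $W$.
\item $F(X)$ contains a divisor $E$ with $(E,E)=-2$ and $(E,g)=6$. It is contracted onto a K3 surface $S$ of degree six by a $\PP^1$-fibration. The class of a fiber is dual to $E$, and the lines of a fiber sweep out a surface of class $W$.
\item The Brauer class of $E\to S$ is a class $\alpha=\alpha(\beta)\neq0$ such that $\langle\eta^2,W\rangle^\perp$ is Hodge isometric to $\Gamma_\beta$, up to the sign of the form.
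\end{itemize}
\end{proposition}

The lattice $\langle\eta^2,W\rangle^\perp$ has cyclic discriminant group. It is not the primitive cohomology of a K3 surface, because $4$ divides $24$, see \cite{H1}. So $\beta$ is of cubic type by Remark \ref{lattice}. Since $\Pic S=\ZZ h$, the surface $S$ is a sextic K3 surface in our sense.

\begin{proposition}\label{cubic}
A very general $X\in\cC_{24}$ is birational to $Y(S,\alpha,\Pi)$ for some plane $\Pi$.
\end{proposition}

\begin{proof}
The three conic pencils $c_1,c_2,c_3$ on the fibers of $\phi$ define a triple cover of $\PP^2$. Let $\Sigma$ be a smooth model of it. It is irreducible, since $\tilde X$ has Picard number two. The conics form a conic bundle $P_\Sigma$ over $\Sigma$, and the generic fiber of $\phi$ is a divisor of degree $(1,1,1)$ in its Weil restriction. The node gives this divisor a point of degree at most two. We must identify $P_\Sigma\to\Sigma$ with $E\to S$, and $\Sigma\to\PP^2$ with a projection of $S$.

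\smallskip
\emph{Step 1. All fibers of $\phi$ are integral rational surfaces.}
As the Picard number is two, no divisor lies in a fiber, and $\eta$ is ample on the fibers. So $\phi$ is flat, with Gorenstein del Pezzo fibers. Every surface in $X$ has degree divisible by $3$. A surface of degree $3$ has class $\eta^2$, since a cubic scroll or cone would put $X$ in $\cC_{12}$. A fiber that is not integral would therefore have class $2\eta^2\neq4\eta^2-W$. An integral Gorenstein del Pezzo surface is rational or a cone over an elliptic curve \cite{HW,Reid}. The vertex of such a cone of degree six has embedding dimension six, so it cannot lie in $\tilde X$.

\smallskip
\emph{Step 2. $P_\Sigma$ is the pullback of $E$ by a rational map $\Sigma\dashrightarrow S$.}
Send each conic to the residual line in its plane. The planes of the conics of one pencil sweep out a threefold of degree four, and $X$ contains no plane. So the residual lines sweep out a cycle of class $4\eta^2-(4\eta^2-W)=W$. The image of the pencil in $F(X)$ thus has the class of a fiber of $E$. It meets $E$ negatively, so it is a fiber of $E$, and the pencil maps to it with degree one.

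\smallskip
\emph{Step 3. The map $\Sigma\dashrightarrow S$ is birational.}
Let $\gamma$ span $H^{3,1}(X)$. The universal line gives a two-form $\gamma_F$ on $F(X)$ with $(\gamma_F,\bar\gamma_F)=-\int_X\gamma\bar\gamma$, see \cite{BD}. Its restriction to $E$ comes from a form $\gamma_S$ on $S$. By the Fujiki relation,
\begin{equation}\label{Fujiki}
6\int_S\gamma_S\bar\gamma_S=\int_{F(X)}\gamma_F\bar\gamma_F\,E\,g=6(\gamma_F,\bar\gamma_F)=-6\int_X\gamma\bar\gamma.
\end{equation}
A family of plane sections of $X$ induces the zero form, because it is pulled back from a Grassmannian. Hence the form $\gamma_\Sigma$ induced by the conics is minus the pullback of $\gamma_S$.

Let $n,n'$ be the two classes of twisted cubics on the generic fiber of $\phi$. With rational coefficients, the diagonal of this fiber is
$$
\tfrac16(\eta^2\times1+1\times\eta^2)+\eta\times\eta-\sum_ic_i\times c_i-n\times n-n'\times n'.
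$$
We spread this out over $\PP^2$ and apply it to $\gamma$. The terms with $\eta$ factor through $H^*(\PP^2)$, so they give zero. So do the terms with $n$ and $n'$, which are represented by plane sections. The error term is supported over a curve in $\PP^2$. It also gives zero, because the threefolds over this curve have no two-forms by Step 1. What remains is $\int_X\gamma\bar\gamma=-\int_\Sigma\gamma_\Sigma\bar\gamma_\Sigma$. Comparison with \eqref{Fujiki} shows that $\Sigma\dashrightarrow S$ has degree one.

\smallskip
\emph{Step 4. The map $S\dashrightarrow\PP^2$ is the projection from a line of $Q$.}
Let $\Lambda\subset\PP^2$ be a general line. The threefold $X_\Lambda=\phi^{-1}(\Lambda)$ is a small resolution of the intersection of $X$ with a quadric through $W$. The normal bundle $\mathcal N$ of the normalization of $W$ in $X$ has $c_1=2\eta$ and $c_2=W^2-2=18$. So the quadric gives a section of $\mathcal N^\vee(2\eta)$ with $18$ zeros, which are simple by Bertini. Two of them lie over the node of $W$. The intersection therefore has $17$ nodes, and $\chi_{\rm top}(X_\Lambda)=-36+2\cdot17=-2$.

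The fibers over $\Lambda$ are integral, and the monodromy over $\Lambda$ is the same as over $\PP^2$. Hence $b_2(X_\Lambda)=2$ and $b_3(X_\Lambda)=8$. The classes $c_i$ are linearly independent. So the decomposition theorem makes $H^1$ of the curve $\Sigma_\Lambda$ over $\Lambda$ a summand of $H^3(X_\Lambda)$, and this curve has genus at most four.

Let $S\dashrightarrow\PP^2$ be given by a net in $|kh|$ with base multiplicities $m_i$, infinitely near points included. Then $6k^2-\sum m_i^2=3$, and adjunction gives $3+\sum m_i\leq6$. This forces $k=1$, with three simple base points. So the center of the projection is a trisecant line of $S$, and it lies on $Q$.
\end{proof}

\begin{remark}\label{restrict}
The computation \eqref{Fujiki} applies to all of $\langle\eta^2,W\rangle^\perp$. The only rational Hodge isometries of this lattice are $\pm1$. So up to sign, the isometry in Proposition \ref{facts} is given by restriction from $F(X)$ to $E$.
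\end{remark}

\subsection{K3 surfaces of genus 13.}\label{genus13}
In this subsection and the next, $S$ is very general, $\beta$ is of Mukai type and $\alpha=\alpha(\beta)$. By Remark \ref{lattice}, $\Gamma_\beta$ is the primitive cohomology of a very general K3 surface $(T,H)$ of degree $24$. We write $M(r,kH,s)$ for moduli spaces of sheaves on $T$, and stable means slope stable.

The K3 surface $M(2,H,6)$ has degree six. Its primitive cohomology contains $\Gamma_\beta$ with index two, as the kernel of the obstruction to a universal bundle \cite{Cal}. There is only one such overlattice, because the discriminant group is cyclic. The only automorphisms of the discriminant group $\ZZ/6$ of $h^\perp$ are $\pm1$. So the Torelli theorem identifies $M(2,H,6)$ and its obstruction class with $(S,\alpha)$. Let $F_s$ be the bundle given by $s\in S$. The Fourier--Mukai transform \cite{Cal}, followed by duality and a twist by $H$, is a contravariant equivalence
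$$
\Psi:D^b(S,\alpha)\to D^b(T),\qquad \Psi(\cO_s)=F_s.
$$

We use the following standard facts, cf.\ \cite{Markman}. A stable sheaf has $v^2\geq-2$. Hence a stable sheaf of rank at least two with $v^2=0$ is locally free. A torsion free sheaf with $c_1=H$ is stable exactly when all its nonzero torsion free quotients have positive degree. A nonsplit extension of such a stable sheaf by $\cO_T$ is stable. As $(5,H,4)^2<-2$, it follows that every $\cB\in M(4,H,3)$ has $h^1=0$ and $h^0=7$. It also follows that every $G\in M(3,H,2)$ has $h^1\leq1$. Equality holds exactly when $G=\cB/\cO_Tv$ for some $\cB\in M(4,H,3)$ and $v\in\PP H^0(\cB)$, and this pair is then unique.

Fix $\cG\in M(3,2H,16)$. A nonsplit extension of $\cG$ by $F_s$ would be stable, since the slopes $1/2$ and $2/3$ are Farey neighbours, and it would have $v^2=-4$. So the only nonzero group $\Ext^i(F_s,\cG)$ is $\Hom(F_s,\cG)=\CC^2$. Thus $\cG=\Psi(\cE)$ for a twisted bundle $\cE$ of rank two. In the same way $\cO_y=\Psi(\cM_y)$ for $y\in T$, where $\cM_y$ is a twisted bundle of rank two. We have $\chi(\cM_y,\cE)=3$. By \eqref{RR}, the determinant of a nonzero map $\cM_y\to\cE$ defines a hyperplane section of $S$.

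\begin{proposition}\label{kernel}
Let $\cE\to M$ be a quotient of length $2$ or $3$, and let $e:\Psi(M)\to\cG$ be the induced map. Its cokernel has finite length $k$. In the first case $\ker e=\cO_T$ and $k=5$. In the second case $\ker e$ is a stable bundle with Mukai vector $(3,H,2+k)$.
\end{proposition}

\begin{proof}
The bundle $\Psi(M)$ is an iterated extension of bundles $F_s$. The image of $e$ has slope between $1/2$ and $2/3$, so its rank and $c_1$ are $(2,H)$ or $(3,2H)$. In the first case its double dual is some $F_s$. Then $\cE\to M$ factors through $\cO_s$, which is absurd. So the cokernel has finite length, and the Mukai vectors follow. In length three, a saturated destabilizing subsheaf of $\ker e$ has rank two and $c_1=H$, so it is some $F_s$. It gives a nonzero map $M\to\cO_s$ that kills $\cE$, which is again absurd.
\end{proof}

\begin{definition}
Let $\cR$ be the variety of pairs $(\ell,\cE\to M)$, where $\ell\in\PP^3$ and $M$ is an invertible quotient of $\cE|_{Z_\ell}$. Let $\cR^\circ$ be the open subset where $k=0$.
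\end{definition}

This is the Weil restriction of $\PP\cE$ along $I\to\PP^3$. It is smooth over $\PP^3$, with irreducible fibers of dimension three. Its fiber over the generic point of a plane is $\cR_K$. By a \emph{ruling} we mean a coordinate line in a fiber $(\PP^1)^3$.

For $\cB\in M(4,H,3)$ put $V=H^0(\cB)$. Let $\tilde\cD\subset T\times\PP V$ be the scheme of pairs $(y,v)$ with $v(y)=0$, and let $\cD$ be its image in $\PP V$.

\begin{proposition}\label{P6}
For general $\cG$ there are a general $\cB\in M(4,H,3)$ and an open embedding $\psi:\cR^\circ\to\PP V=\PP^6$ with the following properties.
\begin{enumerate}
\item A general ruling maps birationally to a line whose preimage in $\tilde\cD$ has length five.
\item The complement of $\psi(\cR^\circ)$ is the union of $\cD$ and a set of dimension at most three.
\end{enumerate}
\end{proposition}

\begin{proof}
We first check that $\cR^\circ$ is not empty. Suppose that $Z_\ell$ is reduced and $e$ is not surjective at $y$. Then some nonzero $\varphi\in\Hom(\cM_y,\cE)=\cG_y^\vee$ dies in $M$, so the hyperplane $\det\varphi$ contains $\ell$. The pairs $(y,[\varphi])$ depend on four parameters, and $\ell$ on one more. They determine $M$ unless $\varphi$ vanishes at a point $s\in Z_\ell$. In that case $\det\varphi=T_sQ$ by $(*)$, and $M$ depends on one parameter. For fixed $y$ the map $\det:\PP^2\to|h|$ is finite, so its image is not contained in the K3 surface $\{T_sQ\}$. The exceptional pairs thus depend on at most three parameters. Altogether we get at most five parameters, whereas $\dim\cR=6$.

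\smallskip
Now take a general ruling. It is given by collinear points $s_1,s_2,s_3$ with bundles $F_i=F_{s_i}$, by fixed maps $F_2\to\cG$ and $F_3\to\cG$, and by a variable $t\in\Hom(F_1,\cG)$. Proposition \ref{kernel} gives an exact sequence
\begin{equation}\label{five}
0\to\cO_T\to F_2\oplus F_3\to\cG\to C\to0,
\end{equation}
where $C$ has length five. Choose a basis $t_0,t_1$ of $\Hom(F_1,\cG)$ such that $t_0:F_1\to C$ is onto, and let $F'$ be its kernel. We claim that $t_1:F_1\to C$ also vanishes on $F'$.

For any $s\in S$, a basis $p_0,p_1$ of $\Hom(F_s,\cG)$ and a local frame $x_1,x_2$ of $F_s$, put
$$
d_s=p_0(x_1)p_1(x_2)-p_0(x_2)p_1(x_1).
$$
This is a section of ${\rm Sym}^2\cG\otimes\cO(-H)$. Its value on $\varphi\in\cG_y^\vee$ is $(\det\varphi)(s)$, so it depends linearly on $s\in\PP^4$. The sections $d_{s_2}$ and $d_{s_3}$ vanish in ${\rm Sym}^2C$. By collinearity, so does $d_{s_1}$.

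Locally on $T$, identify $C$ with $F_1/F'$ by $t_0$, and lift $t_1$ to an endomorphism $B$ of $F_1$. We have shown that $x_1\cdot Bx_2-x_2\cdot Bx_1$ lies in $F_1\cdot F'\subset{\rm Sym}^2F_1$. This expression determines $B$ up to adding a scalar function. Its value for the endomorphism $x\mapsto\det(w,x)w'$ is $w\cdot w'$. So $B$ is a scalar plus a map into $F'$, and the claim follows.

\smallskip
By the claim, $G_t=\ker e$ is an extension of $F'$ by $\cO_T$ for general $t$, and its class is linear in $t$. The bundle $G_t[1]$ is the image under $\Psi$ of $\ker(\cE\to M)$. So $G_t$ determines $\cE$ and the point of $\cR$. In particular $\Hom(F_1,\cG)\to\Ext^1(F',\cO_T)$ is injective. Consider the corresponding extension
\begin{equation}\label{ext}
0\to\cO_T^{\,2}\to\cB\to F'\to0.
\end{equation}
Then $\cB\in M(4,H,3)$ and $G_t=\cB/\cO_Tv_t$, where $v_t$ runs once through the line given by $\cO_T^{\,2}$.

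By semicontinuity $h^1(\ker e)=1$ on all of $\cR^\circ$. As $\cG$ varies, we get an injective morphism from the union of the varieties $\cR^\circ$ to the $\PP^6$-bundle of pairs $(\cB,v)$. Both spaces have dimension eight, so this morphism is birational. Both have rationally connected fibers over a K3 surface. It therefore respects these MRC fibrations. For general $\cG$ we obtain $\psi$, which is an open embedding by Zariski's main theorem.

By \eqref{ext}, the preimage of our line in $\tilde\cD$ is the projectivization of the sheaf $\mathcal Ext^1(F',\cO_T)=\mathcal Ext^2(C,\cO_T)$. By \eqref{five}, this sheaf is cyclic of length five. This proves (1).

\smallskip
The image of $\psi$ misses $\cD$, since $\ker e$ is locally free. Let $v\notin\cD$, so that $G=\cB/\cO_Tv$ is a stable bundle. Approach $v$ along a curve in $\psi(\cR^\circ)$, and take the limit in the closure $\bar\cR$ of $\cR$ in $\PP^3\times{\rm Quot}^3(\cE)$. Let $e$ be the limit map. The flat limit of the kernels has finite colength in $\ker e$, so it is stable. It equals $G$ because moduli of stable sheaves are separated. As $G$ is locally free, $G=\ker e$. It remains to bound $\bar\cR\setminus\cR$. There $Z_\ell$ is not reduced, and $M$ is a noncyclic $\cO_{Z_\ell}$-module with the same cycle as $Z_\ell$. Such $\ell$ depend on two parameters, and $M$ on one more. This proves (2).
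\end{proof}

\subsection{Mukai's model and four quintics.}
Mukai \cite{Mukai} proves that for a general pair $(T,\cB)$ the surface $T$ embeds in $G(3,V)$, with $\cB$ as the quotient bundle, and that
$$
T=\{U:\ \omega_0|_U=\omega_1|_U=0,\ \ \tau\in U\wedge\Lambda^2V\}
$$
for general $\omega_0,\omega_1\in\Lambda^2V^\vee$ and $\tau\in\Lambda^3V$. (He works with the bundle $U^\vee\in M(3,H,4)$, which determines $\cB$ and is determined by it.) Thus $\tilde\cD$ is the smooth fourfold of pairs $(U,v)$ with $v\in U$.

We write $\omega v$ for the covector $\omega(v,\cdot)$, and $\tau(a,b)\in V$ for the contraction of $\tau$ with two covectors. For $v\in V$ put
$$
a=\omega_0v,\quad b=\omega_1v,\quad u=\tau(a,b),\quad c=\omega_0u,\quad u'=\tau(a,c),\quad u''=\tau(b,c).
$$
If $(U,v)\in\tilde\cD$, then $a,b,c\in U^\perp$ and $u,u',u''\in U$. Let $\pi:\PP V\dashrightarrow\PP^3$ be the map induced by $\cR\to\PP^3$.

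\begin{proposition}\label{quintics}
Every quintic hypersurface that contains $\cD$ is irreducible, and is the pullback of a plane by $\pi$.
\end{proposition}

\begin{proof}
A section of $\cB$ has a finite zero scheme, by stability. If its length is $k$, then the double dual of the quotient is stable with vector $(3,H,2+k)$. Hence $k\leq2$, and the fibers of $\tilde\cD\to\PP V$ have length at most two.

This map is an embedding over the locus where $v,u,u',u''$ span a three-dimensional space, because that space is $U$. The complement of this locus has codimension at least two in $\tilde\cD$. To see this, fix $(U,v)$ and vary $(\omega_0,\omega_1,\tau)$. The induced maps $U\to U^\perp$ and $\Lambda^2U^\perp\to U$ are arbitrary. So each of the successive conditions
$$
a\wedge b=0,\qquad u\in\langle v\rangle,\qquad c\in\langle a,b\rangle,\qquad u',u''\in\langle v,u\rangle
$$
has codimension at least two.

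Let $r$ be a quintic form vanishing on $\cD$, and let $\lambda$ be a line as in Proposition \ref{P6}. We claim that the order of $r|_\lambda$ at a point $v$ is at least the length of the preimage of $\lambda$ over $v$. This is clear if the fiber over $v$ has length one.

Otherwise let $A$ be the complete local ring of $\PP V$ at $v$, and let $B$ be the $A$-algebra defined by $\tilde\cD$. It is a quotient of some $A'=A[t]/(t^2-\sigma)$. If the fiber is reduced, then $\sigma$ is a unit. If not, then $\mathfrak m_AB=(x_1,x_2,x_3,t^2)$ for regular parameters $x_i,t$ of $B$, so $\sigma\notin\mathfrak m_A^2$. In both cases $A'$ is regular, and $B$ is defined in it by two equations. So the $A$-module $B$ has generators $1,t$ and a $2\times4$ presentation matrix. The second row presents $B/A\cdot1$. This module is supported in dimension at most two, so the row is a regular sequence. Since $r\cdot1=0$, the element $r$ is the first row applied to a syzygy of the second. All such syzygies are Koszul, so $r$ lies in the ideal of $2\times2$ minors. On $\lambda$ this ideal has colength equal to the length of $B\otimes\cO_\lambda$. The claim follows.

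A general $\lambda$ therefore meets the quintic only at points of $\cD$. A divisor of $\cR^\circ$ which dominates $\PP^3$ meets a general ruling. So on $\cR^\circ$ the quintic is the pullback of a divisor in $\PP^3$, of some degree $j$. If $\pi$ is given by forms of degree $d$, then $jd=5$ by Proposition \ref{P6}(2). The generic fiber of $\pi$ has no rational point, because $\alpha$ is nonzero on $I$. So $d\neq1$ and $j=1$. The pullback of a plane is irreducible, since the fibers of $\cR\to\PP^3$ are.
\end{proof}

\begin{definition}
Let $\omega$ belong to the pencil spanned by $\omega_0$ and $\omega_1$. We define quintic forms on $V$ by
$$
q_\omega=\tau(\omega v,\omega_0u,\omega_1u),\qquad r_\omega=v\wedge u\wedge\iota_{\omega u}\tau\wedge\tau\in\Lambda^7V\cong\CC.
$$
Let $v_\omega$ span the kernel of $\omega$. We define the linear form $f_\omega=\omega'v_\omega$, where $\omega'$ is any other member of the pencil.
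\end{definition}

Both quintics are linear in $\omega$. They vanish on $\cD$: the arguments of $q_\omega$ lie in $U^\perp$, and all four factors of $r_\omega$ lie in the ideal generated by $U$. The points $v_\omega$ form a twisted cubic $\Gamma$, and every $f_\omega$ vanishes on $\Gamma$.

\begin{proposition}\label{good}
For general $\omega$ the quintic $r_\omega$ is nonzero, so it defines a plane $\Pi$. A component of $\{r_\omega=f_\omega=0\}$ is birational to a good hyperplane section over $\Pi$.
\end{proposition}

\begin{proof}
The vector $u$ vanishes along $\Gamma$. So all our quintics are singular along $\Gamma$, and $q_{\omega'}$ vanishes to order three at $v_{\omega'}$. We compute the quadratic terms in an example. Take a basis $e_0,\dots,e_3,g_1,g_2,g_3$ of $V$ and put
$$
\omega_0=\sum_{i=1}^3e_i^*\wedge g_i^*,\qquad\omega_1=\sum_{i=1}^3e_{i-1}^*\wedge g_i^*,\qquad\omega=\omega_0+\omega_1,
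$$
$$
\tau=\tau_++\tau_-,\qquad\tau_+=g_1\wedge e_3\wedge e_1,\qquad\tau_-=(g_1+e_2)\wedge g_3\wedge g_2.
$$
Then $v_{\omega_0}=e_0$. At $v=e_0+\sum x_ie_i+\sum y_ig_i$ we have $f_\omega=y_1-y_2+y_3$. To first order $\pm u=u_++u_-$, where $u_+=y_1e_3-y_3e_1$ and $u_-=x_3g_2-x_2g_3$. For any covector $\xi$,
$$
(u_++u_-)\wedge\iota_\xi\tau\wedge\tau=\xi(u_+-u_-)\,\tau_+\wedge\tau_-.
$$
Up to nonzero constants, the quadratic terms of $r_{\omega_0}$, $r_{\omega_1}$ and $q_{\omega_1}$ are therefore
$$
x_2y_1,\qquad x_3y_3,\qquad x_2x_3+y_1y_3.
$$
In the direction $e_2+e_3$ the first two vanish, as does $f_\omega$, while the third does not. The differentials of these four functions are independent there.

It follows that for general $\omega_0,\omega_1,\tau$ there is a normal direction to $\Gamma$ at $v_{\omega_0}$ with the following properties. The form $f_\omega$ and the quadratic term of $r_\omega$ vanish, the quadratic term of $q_{\omega_1}$ does not, and the four differentials are independent. In particular $r_\omega\neq0$. By symmetry $q_{\omega_0}\neq0$, so $\pi=(r_{\omega_0}:r_{\omega_1}:q_{\omega_0}:q_{\omega_1})$.

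Now fix $\omega$, let $\omega_0$ move in the pencil, and blow up $\Gamma$. Near these directions the strict transform of $\{r_\omega=f_\omega=0\}$ is smooth, and $\pi$ is regular on it. Let $Z$ be its intersection with the exceptional divisor. The part of $Z$ over $v_{\omega_0}$ dominates the line $q_{\omega_0}=0$ of $\Pi$, and these lines form a pencil. So $Z$ dominates $\Pi$. Its generic fiber is open in an intersection of two quadrics in a projective space over $K$. It thus has closed points of degree at most four.

The component of $\{r_\omega=f_\omega=0\}$ that we have found dominates $\Pi$. It is not $\cD$, because $q_{\omega_1}$ does not vanish on it. By Proposition \ref{P6}(2) it meets $\psi(\cR^\circ)$. By Proposition \ref{P6}(1) the form $f_\omega$ defines a hyperplane section of $\cR_K$. This section is irreducible, so it is birational to our component. It is good by the Lang--Nishimura lemma.
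\end{proof}

\begin{proposition}\label{rational}
For general $\omega$ the variety $\{r_\omega=f_\omega=0\}$ is irreducible and rational. Consequently $Y(S,\alpha,\Pi)$ is rational for some plane $\Pi$.
\end{proposition}

\begin{proof}
We may assume that $\omega=\omega_0$. Write $r$, $f$ and $v_0$ for $r_\omega$, $f_\omega$ and $v_\omega$. Consider the projective varieties
$$
N=\{(U,v):\ v\in U,\ \omega_0|_U=0,\ \omega_1(v,U)=0\},\qquad N_\tau=N\cap\{\tau\in U\wedge\Lambda^2V\}.
$$
Suppose that $a,b,c$ are independent at $v$. The vectors $v,u,u',u''$ lie in the four-dimensional space $\langle a,b,c\rangle^\perp$. If $e_a,e_b,e_c$ are vectors dual to $a,b,c$, then expanding $\tau$ gives
$$
r(v)=\pm2\,e_a\wedge e_b\wedge e_c\wedge v\wedge u\wedge u'\wedge u''.
$$
So if $r(v)=0$, the four vectors lie in a three-dimensional $U\subset\langle a,b,c\rangle^\perp$. Then $\tau$ vanishes on $\Lambda^3U^\perp$. Also $\omega_0|_U=0$, since $v$ and $u$ are independent and orthogonal to $U$. Thus $(U,v)\in N_\tau$. The quintic is irreducible, and $a,b,c$ are independent at a general point of $\cD$. Hence the image of $N_\tau$ contains the whole quintic.

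Let $N^f\subset N$ be given by $f(v)=0$. Its fiber over $v\notin\Gamma$ is a hyperplane section of $G(2,4)$, and its part over $\Gamma$ has dimension at most seven. So it has a single component of maximal dimension eight. The condition on $\tau$ is the vanishing of a general section of a globally generated bundle of rank four. Therefore every component of $\{r=f=0\}$ is the image of a four-dimensional component of $N^f\cap N_\tau$. Moreover, it is enough to study a dense open subset of the irreducible variety of triples $(U,v,\tau)$ over the main component of $N^f$.

At a general triple $v_0\notin U$. The map $\Lambda^2U^\perp\to U$ given by $\tau$ is arbitrary, so $v,u,u'$ span $U$. Thus $v$ determines $U$. Conversely, $v$ is the kernel of $\omega_1|_U$.

The image $A$ of $U\cap f^\perp$ in the five-dimensional space $f^\perp/v_0$ is a plane, isotropic for both forms. Such planes form a rational fourfold. Indeed, intersection with a fixed hyperplane makes it birational to a projective line bundle over $\PP^3$. We claim that a general $A$ comes from exactly one $U$. The image $\bar U$ of $U$ in $\bar V=V/v_0$ belongs to the pencil of Lagrangian subspaces containing $A$. The linear equation $\bar\tau\wedge\det\bar U=0$ picks out one of them. Then $U$ is the graph of a linear form on $\bar U$, and the three remaining equations are affine linear in this form. Their matrix is the component of $\bar\tau$ in $\bar U\otimes\Lambda^2(\bar V/\bar U)$, which is invertible at a general triple. Finally, $\omega_1$ vanishes on the plane $U\cap f^\perp$, so the kernel of $\omega_1|_U$ lies in $f^\perp$. This proves the claim. The last statement follows from Proposition \ref{good}.
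\end{proof}

\subsection{Main theorem.}
Let $m$ be an odd multiple of $3$. The primitive cohomology lattice of a cubic fourfold has two hyperbolic planes as an orthogonal summand. Choose primitive vectors of squares $8$ and $2m^2$, one in each plane. Their span has no vectors of square $2$ or $6$. So a very general period orthogonal to them lies outside $\cC_2\cup\cC_6$, and is the period of a smooth cubic \cite{Laza,Loo}. We get an irreducible divisor $\mathcal F_m\subset\cC_{24}$, of dimension $18$, whose very general member has
\begin{equation}\label{A}
H^{2,2}(X,\ZZ)=\langle3\rangle\oplus\langle8\rangle\oplus\langle2m^2\rangle.
\end{equation}

\begin{proposition}\label{Hilb}
If \eqref{A} holds for $X\in\mathcal F_m$, then $F(X)$ is not birational to the Hilbert square of a K3 surface.
\end{proposition}

\begin{proof}
By \cite[Theorem 2]{Add}, such a birational map exists if and only if $X\in\cC_d$ for some $d$ with $a^2d=2n^2+2n+2$, where $a$ and $n$ are integers. By \eqref{A}, $a^2d$ has the form $6(4x^2+m^2y^2)$. Then $2n+1=3z$ for an integer $z$. With $w=my/3$ the equation becomes $3z^2+1=16x^2+36w^2$, that is,
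$$
(4x-1)(4x+1)=3(z^2-12w^2).
$$
We may assume that $x>0$. The two factors on the left are coprime, and exactly one is divisible by $3$. A prime $p\equiv\pm5\pmod{12}$ is inert in $\mathbb Q(\sqrt3)$, so it divides the right side to an even power. Hence the factor prime to $3$ is $\pm1$ modulo $12$. But if $3\mid4x-1$, then $4x+1\equiv5\pmod{12}$, and if $3\mid4x+1$, then $4x-1\equiv7\pmod{12}$.
\end{proof}

This argument is of the kind familiar from spinor exceptions of ternary quadratic forms, see \cite{CX}.

\begin{theorem}\label{main}
For all but finitely many odd multiples $m$ of $3$, a very general cubic fourfold $X\in\mathcal F_m$ is rational, and $F(X)$ is not birational to the Hilbert square of any K3 surface.
\end{theorem}

\begin{proof}
By Proposition \ref{Hilb}, only rationality remains to be proved. The conic bundles, planes, hyperplane sections, closed points and birational maps in Propositions \ref{cubic} and \ref{rational} are algebraic. They spread out from the geometric generic points of the moduli spaces. So, as long as $\alpha\neq0$, Proposition \ref{cubic} holds for all $X$ in a dense open subset $\mathcal U_1\subset\cC_{24}$. By Remark \ref{restrict}, so does the Hodge isometry with $\Gamma_\beta$. Likewise, as long as $\alpha\neq0$, Proposition \ref{rational} holds for all $S$ in a dense open subset $\mathcal U_2$ of the moduli space of sextic K3 surfaces, and for each of the finitely many classes of Mukai type on $S$.

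The divisors $\mathcal F_m$ are distinct, so all but finitely many meet $\mathcal U_1$. Let $X$ be very general in one of these, and let $(S,\beta)$ be attached to it. The last summand of \eqref{A} gives a class $D\in\Pic S$ with
$$
D\cdot h=0,\qquad D^2=-2m^2,\qquad D\cdot\beta\equiv0\pmod2.
$$
It is primitive in $\Gamma_\beta$, and it is not divisible by two in $h^\perp$. So it generates $h^\perp\cap\Pic S$. The surfaces $S$ thus fill a divisor in moduli which determines $m$. After discarding finitely many more $m$, we have $S\in\mathcal U_2$.

None of the classes $h/2$, $D/2$ and $(h+D)/2$ has even integral square. Hence $\langle h,D\rangle$ has odd index in $\Pic S$, and every divisor on $S$ has even degree. Since $\beta\cdot h$ is odd, $\alpha=\alpha(\beta)$ is nonzero.

The class $\beta'=\beta+D$ is another lift of $\alpha$. The number $\beta'\cdot h$ is odd, and
$$
\beta'^2\equiv\beta^2-2m^2\equiv0\pmod4.
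$$
So $\beta$ is of cubic type and $\beta'$ is of Mukai type. By Proposition \ref{cubic}, $X$ is birational to some $Y(S,\alpha,\Pi)$. By Proposition \ref{rational}, some $Y(S,\alpha,\Pi')$ is rational. The two are birational by Proposition \ref{plane}.
\end{proof}

\begin{remark}
Rationality specializes in smooth families \cite{KT}, so for these $m$ every member of $\mathcal F_m$ is rational. The proof does not say which $m$, if any, have to be excluded. The first candidate is $m=3$, where $\mathcal F_3\subset\cC_{24}\cap\cC_{54}\cap\cC_{78}$.
\end{remark}

\end{document}
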